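\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1.0in]{geometry}
\usepackage{enumitem}
\setlist[enumerate]{label=$(\mathrm{\roman*})$}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem*{oneclaim}{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
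\newcommand{\sI}{\mathscr{I}}
\newcommand{\sJ}{\mathscr{J}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\Cf}{\textit{cf.}\;}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\title[Zero-cycles and rational points]{Generation of zero-cycles by rational points over a local field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a projective variety with good or split semistable reduction over a local field $k$. We show that $CH_0(X)$ is generated, integrally, by the $k$-rational points once the order of the residue field exceeds a bound depending only on the number of variables and the degrees of the equations of a model. The ramification of $k$ plays no role. Consequently, the Somekawa $K$-groups of abelian varieties with good reduction are generated by symbols over the ground field when the residue field is large. For $p$-adic $k$, we also bound the exponent of the finite part of these groups in terms of $p$, the dimension and the ramification index alone. Neither ordinarity nor rationality of torsion points is assumed.
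\end{abstract}

\maketitle

\section{Introduction}
Let $k$ be a \textbf{local field}, by which we mean a complete discretely valued field of any characteristic whose residue field $\F_k$ is finite, of order $q$. The subject of this note is the Chow group $CH_0(X)$ of a projective smooth variety $X$ over $k$. When $X=X_1\times\cdots\times X_d$ is a product of curves with rational points and Jacobian varieties $J_i$, its degree zero part $A_0(X)$ fits into a split exact sequence
\begin{equation}\label{seq:RS}
0\to \bigoplus_{r\ge 2}\ \bigoplus_{i_1<\dots<i_r}K(k;J_{i_1},\dots,J_{i_r})\to A_0(X)\to \prod_{i=1}^d J_i(k)\to 0
\end{equation}
(\cite[Section 2]{RS00}). The left term is the \textbf{Albanese kernel}, and its summands are \textbf{Somekawa $K$-groups}. The group $V(C)\simeq K(k;J,\Gm)$ in the class field theory of a curve $C$ with Jacobian variety $J$ is of the same kind.

All these groups are defined by generators over every finite extension of $k$. Gazaki and Hiranouchi \cite{GH22} bound the finite part of $V(C)$ by finding generators modulo $p$ over one explicit field, when $J$ is ordinary or an elliptic curve. Our first result says that the ground field suffices in much greater generality, and without reducing modulo any integer.

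\begin{thm}[\Cf Theorem \ref{thm:main}]\label{thm:A}
For each $N\ge1$ there is a constant $c(N)$ with the following property. Let $k$ be any local field, and let $\sX\subset\PP^N_{\O_k}$ be an equidimensional closed subscheme defined by forms of degree at most $N$, with generic fiber $X$. Assume that $\sX$ is smooth over $\O_k$, or more generally polystable $($Definition \ref{def:poly}$)$.
\begin{enumerate}
\item If $q\ge c(N)$ and the components of the special fiber are geometrically irreducible, then $CH_0(X)$ is generated by $X(k)$.
\item In all cases, $CH_0(X)$ is generated by the closed points $x$ such that $k(x)/k$ is unramified of degree at most $c(N)$.
\end{enumerate}
\end{thm}

\begin{thm}[\Cf Theorem \ref{thm:symbols}]\label{thm:B}
Let $G_1$ be $\Gm$ or an abelian variety with good reduction, and let $G_2,\dots,G_r$ be abelian varieties with good reduction. If $q$ exceeds a constant depending only on $\sum_i\dim G_i$, then the map
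\[
G_1(k)\otimes\cdots\otimes G_r(k)\to K(k;G_1,\dots,G_r)
\]
is surjective. In particular, for a curve $C$ with good reduction and a rational point, $V(C)$ is a quotient of $J(k)\otimes k^\times$ once $q$ is large compared with the genus.
\end{thm}

Suppose now that $k$ is a finite extension of $\Q_p$ with ramification index $e_k$. We use the invariant
\[
R=\min\{s\ge0\mid e_k<(p-1)p^s\}
\]
which appears in \cite[Section 5]{GH22}. The next theorem gives, for the groups in \eqref{seq:RS}, an upper bound of the type proved there for $V(C)$.

\begin{thm}[\Cf Theorem \ref{thm:exp}]\label{thm:C}
Let $A_1,\dots,A_r$ $(r\ge2)$ be abelian varieties with good reduction over a $p$-adic field $k$, and put $g=\sum_i\dim A_i$. Then $K(k;A_1,\dots,A_r)$ is the direct sum of a divisible group and a finite group annihilated by
\[
p^{\,b(g)(R+1)},
\]
where $b(g)$ is an integer depending only on $g$.
\end{thm}

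\begin{rem}
Colliot-Th\'el\`ene \cite{CT95} and Raskind--Spiess \cite{RS00} conjectured that the Albanese kernel of every projective smooth variety over a $p$-adic field is the direct sum of a finite group and a divisible group. The part prime to $p$ is treated by Saito and Sato \cite{SS10}. The $p$-part was obtained in \cite{RS00} for products of curves whose Jacobians have split semi-ordinary reduction, and in \cite{GL22} for products of elliptic curves with at most one supersingular factor. For the case of two supersingular factors, see \cite{DLP25}. Theorem \ref{thm:C} contains the conjecture for the products in \eqref{seq:RS} whose Jacobians have good reduction. Its point is that the exponent is bounded independently of the abelian varieties and of the residue field. The linear dependence on $R$ cannot be improved (Example \ref{ex:sharp}).

We do not prove the conjecture for arbitrary reduction. For potentially good reduction we obtain only a uniform exponent, and not finiteness (Corollary \ref{cor:pot}). The constants $c(N)$ and $b(g)$ are not made explicit.
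\end{rem}

Theorem \ref{thm:A} is proved in Section \ref{sec:var}. We first place a ramified point on a relative curve with reduced special fiber, where it can be traded for unramified points. Moving arguments of this kind are used with finite coefficients in \cite{SS10} and \cite{KEW16}. We then place an unramified point of degree $f$ on a relative curve of genus $O(f)$, where the Weil bound replaces it by points of degree $O(\log f)$. This device is Deligne's \cite{Del12}, who applied it to traces of Frobenius. The use of generators of bounded degree to obtain finiteness goes back at least to \cite{CT05}. Theorem \ref{thm:C} is proved in Section \ref{sec:AV} from Weil reciprocity on a single curve and a uniform form of the algebraic independence of abelian integrals.

\subsection*{Notation}
For a finite extension $L/k$, we write
\begin{itemize}
\item $\O_L$: the valuation ring of $L$, with maximal ideal $\m_L$, and
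\item $\F_L$: its residue field.
\end{itemize}
We fix a uniformizer $\pi$ of $k$. For an $\O_k$-scheme $\sX$, the generic and special fibers are $X$ and $\ol X$. A bar also denotes reduction of sections and sheaves. A closed point $x\in X$ is \textbf{integral} if it extends to a morphism $\Spec\O_{k(x)}\to\sX$, and \textbf{unramified} if $k(x)/k$ is unramified. On $\ol{\Q}_p$ we normalize the absolute value by $|p|=1/p$.

\section{Preliminaries}

\subsection*{Zero-cycles and symbols}
\begin{dfn}
For a separated $k$-scheme $X$ of finite type, let $h_0(X)$ be the group of zero-cycles on $X$ modulo the cycles $\varphi_*\dv(f)$. Here $C$ is a normal projective integral curve over $k$, $\varphi\colon C^0\to X$ is a morphism on a dense open subset of $C$, and $f\in k(C)^\times$ takes the value $1$ at each point of $C\smallsetminus C^0$.
\end{dfn}

This is the Suslin homology group in degree zero, but only the definition above will be used. It equals $CH_0(X)$ when $X$ is proper.

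Let $G_1$ be $\Gm$ or an abelian variety, and let $G_2,\dots,G_r$ be abelian varieties. The group $K(k;G_1,\dots,G_r)$ of \cite{Som90} is generated by multilinear symbols $\{a_1,\dots,a_r\}_{L/k}$, where $L/k$ is finite and $a_i\in G_i(L)$. The relations are the \textbf{projection formula}
\[
\{a_1,\dots,N_{L'/L}(a_i'),\dots,a_r\}_{L/k}=\{a_1,\dots,a_i',\dots,a_r\}_{L'/k}
\]
and \textbf{Weil reciprocity}
\[
\sum_{P\in C}\{\partial_P(g_1,f),g_2(P),\dots,g_r(P)\}_{k(P)/k}=0
\]
for $C$ as above, $f\in k(C)^\times$ and $g_i\in G_i(k(C))$. The local symbol $\partial_P(g_1,f)$ is $\ord_P(f)\cdot g_1(P)$ if $g_1$ is defined at $P$. For $G_1=\Gm$ it is the tame symbol, which is trivial when $f(P)=1$. Hence we have a surjective homomorphism
\begin{equation}\label{eq:symb}
h_0(G_1\times\dots\times G_r)\to K(k;G_1,\dots,G_r),\qquad [x]\mapsto\{x_1,\dots,x_r\}_{k(x)/k}.
\end{equation}

\subsection*{Polystable schemes}
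\begin{dfn}\label{def:poly}
An $\O_k$-scheme of finite type is \textbf{polystable} if, locally for the Zariski topology, it is smooth over a finite product over $\O_k$ of schemes
\[
\Spec\O_k[x_1,\dots,x_n]/(x_1\cdots x_n-\pi).
\]
It is \textbf{split} if the irreducible components of its special fiber are geometrically irreducible.
\end{dfn}

Smooth schemes, strictly semistable schemes and their products are polystable. A polystable scheme is flat and Cohen--Macaulay, with smooth generic fiber and reduced special fiber. At an unramified integral point exactly one coordinate in each factor is a non-unit. Such a point therefore specializes into the smooth locus.

\subsection*{General choices over a finite field}
\begin{lem}\label{lem:general}
Let $S$ be a scheme of finite type over $\Z$, and let $B\subset\Aff^n_S$ be constructible. There is a constant $c$ such that, if $q>c$ and $s\in S(\ol{\F}_q)$ is a point for which $B_s$ is not dense, then $\F_q^n\not\subset B_s$.
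\end{lem}
\begin{proof}
By Noetherian induction on $S$, all the non-dense geometric fibers $B_s$ lie in hypersurfaces of degree at most some $c$. A non-zero polynomial over $\ol{\F}_q$ of degree less than $q$ does not vanish identically on $\F_q^n$.
\end{proof}

We shall apply this to conditions of smoothness and \'etaleness, and to conditions on the number of geometric components of a fiber. All of them are constructible (\cite[Section 9]{EGA}). Closed subschemes of $\PP^N$ defined by forms of degree at most $N$ are the fibers of one family of finite type over $\Z$.

\section{Relative curves}
In this section we fix the following data:
\begin{itemize}
\item $\sC$: a projective flat $\O_k$-scheme of pure relative dimension one, such that $\ol C$ is reduced. Then $C$ is reduced as well.
\item $\sZ\subset\sC$: a closed subscheme, possibly empty, which is finite and flat over $\O_k$. Its ideal is $\sI$. By flatness, $\ol{\sI}$ is the ideal of $\ol Z$.
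\item $\nu\colon\coprod_jC_j\to\ol C$: the normalization. The curve $C_j$ has constant field $\F_j$ and genus $g_j$.
\item $\m=\sum_j\m_j$: an effective divisor on $\coprod_jC_j$ such that $\nu_*\O(-\m)\subset\ol{\sI}$. We require its support to be $\nu^{-1}(T)$ for a finite set $T\subset\ol C$ containing $\ol Z$ and the singular points.
\item $w\ge1$: a number with $2g_j+\deg_{\F_j}\m_j\le w$ for all $j$.
\end{itemize}
We also fix an integer $m\ge1$ such that
\begin{equation}\label{eq:m}
q^{m/2}\ge3w.
\end{equation}
Let $\Sigma$ be the set of closed points of $\ol C\smallsetminus T$ whose degree over the corresponding field $\F_j$ is at most $m+1$. When $m=1$, we keep in $\Sigma$ only the points of degree one over $\F_j$.

\subsection*{The special fiber}
\begin{lem}\label{lem:Weil}
\begin{enumerate}
\item Every Cartier divisor on $\ol C$ supported away from $\ol Z$ is the sum of a divisor supported on $\Sigma$ and the divisor of a rational function which is regular and equal to $1$ along $\ol Z$.
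\item There is a reduced effective divisor $\ol A$ supported on $\Sigma$ with $H^1(\ol C,\ol{\sI}(\ol A))=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $Q=\#\F_j\ge q$ and $U=C_j\smallsetminus\m_j$. For $n\ge m$, the Weil bound and \eqref{eq:m} give
\begin{equation}\label{eq:count}
\#U(\F_{Q^n})\ge Q^n-wQ^{n/2}\ge2wQ^{n/2}.
\end{equation}

\noindent(i) We first show that the points of $\Sigma$ on $C_j$ generate the ray class group of $C_j$ modulo $\m_j$. This group is finitely generated, so it is enough to consider a character $\psi$ of finite order which is trivial on these points.

Suppose that $\psi$ is non-trivial on the classes of degree zero. Its $L$-function on $U$ is then a polynomial of degree at most $2g_j-2+\deg\m_j$, whose inverse roots have absolute value at most $Q^{1/2}$ (Weil; see \cite[Chapter 9]{Ros02}). The associated character sum over $U(\F_{Q^m})$ thus has absolute value at most $wQ^{m/2}$. But all its terms are $1$, which contradicts \eqref{eq:count}. Therefore $\psi$ factors through the degree. By \eqref{eq:count}, $U$ has a point of degree dividing $m$ and a point of degree dividing $m+1$, so $\psi$ is trivial. When $m=1$, the first point is enough.

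Now take a Cartier divisor as in the statement. Its line bundle is trivial on the semilocal ring of $\ol C$ at $T$. Units lift along surjections of semilocal rings, so there is a generator which is $1$ on $\ol Z$. Using it, we move the divisor away from $T$. A function congruent to $1$ modulo $\m$ is a unit of $\ol C$ along $T$, and is $1$ on $\ol Z$. The assertion now follows from the generation of the ray class groups.

\smallskip\noindent(ii) Let $\ol A$ be the sum of the points of $\Sigma$ whose degree over $\F_j$ divides $m$. By \eqref{eq:count}, its degree on $C_j$ exceeds $2g_j-2+\deg\m_j$. Hence $H^1(\ol C,\nu_*\O(\ol A-\m))=0$. This sheaf is a subsheaf of $\ol{\sI}(\ol A)$ with quotient of finite support, and (ii) follows.
\end{proof}

\subsection*{Lifting to the generic fiber}
We say that a closed point $P\in C$ is a \textbf{$\Sigma$-point} if its closure is \'etale over $\O_k$ and meets $\ol C$ at a point of $\Sigma$. Such a point is unramified, and has the same degree as its specialization. Each point of $\Sigma$ lifts to a $\Sigma$-point, because $\sC$ is smooth there.

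\begin{prop}\label{prop:curve}
Let $\varphi\colon C\smallsetminus Z\to X$ be a morphism to a separated $k$-scheme of finite type. Let $\sE\subset\sC$ be an effective relative Cartier divisor disjoint from $\sZ$. Then $\varphi_*[E]\in h_0(X)$ is an integral linear combination of the classes $\varphi_*[P]$ of $\Sigma$-points $P$.
\end{prop}
\begin{proof}
Apply Lemma \ref{lem:Weil} (i) to $\ol E$, and let $\ol B$ be the resulting divisor supported on $\Sigma$. Take $\ol A$ as in Lemma \ref{lem:Weil} (ii). Lift $\ol A$ and $\ol B$ to combinations $\sA$ and $\sB$ of closures of $\Sigma$-points, and put
\[
\sL=\O_{\sC}(\sE-\sB+\sA).
\]
This bundle is canonically trivial on $\sZ$. By construction, $\ol{\sL}$ has a section $\ol s$ with divisor $\ol A$ and with $\ol s|_{\ol Z}=1$.

The sheaf $\sI\sL$ is flat over $\O_k$, and its special fiber is isomorphic to $\ol{\sI}(\ol A)$. Hence $H^1(\sC,\sI\sL)=0$, and every section of its special fiber lifts. The vanishing gives a section $s_0$ of $\sL$ with $s_0|_{\sZ}=1$. Adding a lift of $\ol s-\ol s_0$, we obtain a section $s$ of $\sL$ which lifts $\ol s$ and satisfies $s|_{\sZ}=1$.

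The zero scheme $\sA'$ of $s$ is finite and flat over $\O_k$, with reduced special fiber $\ol A$. It is therefore \'etale, and $A'$ is a sum of $\Sigma$-points. On $C$, the section $s$ is a rational function with divisor $A'-A+B-E$ and value $1$ on $Z$. Pulling it back to the normalization of $C$, we get
\[
\varphi_*[E]=\varphi_*([A']-[A]+[B])\quad\text{in }h_0(X).\qedhere
\]
\end{proof}

\section{Varieties over a local field}\label{sec:var}
To include $\Gm$ in the applications, we prove Theorem \ref{thm:A} for open subschemes as well. The notation in this section is as follows:
\begin{itemize}
\item $\sY\subset\PP^N_{\O_k}$: a polystable closed subscheme of pure relative dimension $d$, defined by forms of degree at most $N$.
\item $\sD\subset\sY$: a closed subscheme, possibly empty, defined by forms of degree at most $N$ and containing no component of $\ol Y$.
\item $\sX=\sY\smallsetminus\sD$. Integrality of points refers to $\sX$.
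\end{itemize}
The constants $c_1,c_2,c_3$ and $f_0$ below depend only on $N$. The case $d=0$ is trivial, so we assume $d\ge1$.

\subsection*{Ramified points}
\begin{prop}\label{prop:ram}
The class in $h_0(X)$ of an integral point is an integral linear combination of classes of unramified integral points.
\end{prop}
\begin{proof}
Let $x$ be an integral point, and let $e\ge2$ be the ramification index of $L=k(x)$ over $k$. Denote by $\O'$ the valuation ring of the maximal unramified subextension of $L/k$. An Eisenstein equation gives
\[
\O_L=\O'[t]/(t^e-\pi h(t)),\qquad h(0)\in\O'^{\times}.
\]
We separate the $e$ factors of $t^e$ by introducing a second variable. Put
\[
B=\O'[s,t]\Big/\Big(\prod_{j=1}^e(t-s^j)-\pi h(t)\Big).
\]
This ring is flat over $\O_k$, its special fiber is reduced, and $B/sB=\O_L$. It is regular at the maximal ideal $(\pi,s,t)$. Let $B^h$ be its henselization there.

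\begin{oneclaim}
The morphism $\Spec\O_L\to\sX$ extends to $\Spec B^h$.
\end{oneclaim}
\begin{proof}
A point of a smooth scheme lifts from a non-zero quotient of a henselian local ring to the ring itself. By Definition \ref{def:poly}, it is thus enough to treat a single factor $x_1\cdots x_n=\pi$. Write $x_i=u_it^{a_i}$ in $\O_L$, with units $u_i$. Then $\sum a_i=e$ and $\prod u_i=h(t)^{-1}$. Lift the $u_i$ to units $\wt u_i$ of $B^h$ with $\prod\wt u_i=h(t)^{-1}$. Partition $\{1,\dots,e\}$ into sets $I_i$ with $\#I_i=a_i$. The elements
\[
\wt x_i=\wt u_i\prod_{j\in I_i}(t-s^j)
\]
lift the $x_i$, and their product is $\pi$.
\end{proof}

The extension is defined on an \'etale neighborhood. So there is an integral regular affine relative curve $\sC^0$ over $\O_k$, with reduced special fiber, and a morphism $\varphi\colon\sC^0\to\sX$. It contains $\sE=\Spec\O_L$ as a Cartier divisor, and $\varphi_*[E]=[x]$.

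Normalize a projective closure of $\sC^0$. Over a henselian discrete valuation ring, any proper subset of the components of the special fiber of a normal projective relative curve can be contracted (\cite[Theorem 8.3.36]{Liu02}). Contract those which do not meet $\sC^0$. We obtain a normal projective curve $\sC\supset\sC^0$ such that $\ol{C^0}$ is dense in $\ol C$. As $\sC$ is normal, $\ol C$ has no embedded points, and hence is reduced.

Let $\sZ$ be the reduced closure of $C\smallsetminus C^0$. It is disjoint from $\sC^0$, and so from $\sE$. Choose $\m$ so that $T$ contains $\ol C\smallsetminus\ol{C^0}$, and then choose $m$ satisfying \eqref{eq:m}. The closure of a $\Sigma$-point lies in $\sC^0$, so its image in $X$ is an unramified integral point. Proposition \ref{prop:curve} finishes the proof.
\end{proof}

\subsection*{Unramified points}
\begin{prop}\label{prop:unr}
There are constants $c_1\le c_3$ and $f_0$ for which the following hold. Let $x$ be an unramified integral point of degree $f\ge2$.
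\begin{enumerate}
\item If $q\ge c_1$ and $f>f_0$, then $[x]\in h_0(X)$ is a combination of unramified integral points of degree less than $f$.
\item If $q\ge c_3$, $f\le f_0$ and $\sY$ is split, then $[x]$ is a combination of points of $\sX(\O_k)$.
\end{enumerate}
\end{prop}
\begin{proof}
\textbf{(A finite projection)} The specialization $\ol x$ is a smooth point of the reduced scheme $\ol Y$. A general tuple of linear forms $(l_0,\dots,l_d)$ over $\ol{\F}_k$ has no common zero on $\ol Y$ and satisfies $l_0(\ol x)\ne0$. The morphism to $\PP^d$ which it defines is \'etale at $\ol x$ and at the generic points of $\ol Y$. It suffices to impose these conditions at one geometric point above $\ol x$. So Lemma \ref{lem:general} provides such a tuple over $\F_k$ when $q\ge c_1$, with $c_1$ independent of $f$. Lifting it, we obtain a finite morphism
\[
\pr\colon\sY\to\PP^d_{\O_k}.
\]
It is flat, because $\sY$ is Cohen--Macaulay. Let $\delta$ and $\delta'$ be the rank and the degree of the vector bundle $\pr_*\O_{\sY}$. They are determined by the Hilbert polynomial of $\ol Y$, and hence are bounded in terms of $N$.

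Let $\Delta\subset\Aff^d_{\F_k}=\{l_0\ne0\}$ be the set of points whose fiber is not \'etale or meets $\ol D$. It is a proper closed subset. After increasing $c_1$, Lemma \ref{lem:general} shows that its complement has an $\F_k$-point.

\smallskip\noindent\textbf{(A curve through $x$)} Write $\O_{k(x)}=\O_k[t]/(H)$, where $H$ is monic of degree $f$ and irreducible modulo $\pi$. Represent $\pr(x)\in\O_{k(x)}^d$ by a vector $\phi_0\in\O_k[t]^d$ of degree less than $f$. For $\lambda,\mu\in\O_k^d$, put
\[
\phi=\phi_0+(\lambda+\mu t)H.
\]
Since $H(0)$ is a unit, we can choose $\lambda$ and $\mu$ so that
\begin{equation}\label{eq:lm}
\ol\mu\ne0\qquad\text{and}\qquad\ol\phi(0)\notin\Delta.
\end{equation}
By the first condition, $\phi$ extends to a morphism $\PP^1_{\O_k}\to\PP^d_{\O_k}$ of degree $f+1$. Define
\[
\sC=\PP^1_{\O_k}\times_{\phi,\,\PP^d,\,\pr}\sY,
\]
and let $\varphi\colon\sC\to\sY$ be the projection. The curve $\sC$ is finite and flat of degree $\delta$ over $\PP^1_{\O_k}$. By the second condition, $\ol C$ is generically \'etale over $\PP^1$, hence reduced, and $\varphi^{-1}(\sD)$ is finite over $\O_k$. Let $\sZ$ be the schematic closure of the generic fiber of $\varphi^{-1}(\sD)$.

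The pair $(t,x)$ defines a closed immersion of $\sE=\Spec\O_{k(x)}$ into the smooth locus of $\sC$. Thus $\sE$ is a relative Cartier divisor disjoint from $\sZ$, and $\varphi_*[E]=[x]$.

\begin{oneclaim}
We can choose $\m$ with $T\supset\varphi^{-1}(\ol D)$ and $w=c_2f$.
\end{oneclaim}
\begin{proof}
Put $\wt\O=\nu_*\O$ and $\epsilon=\dim_{\F_k}H^0(\wt\O/\O_{\ol C})$. By Riemann--Roch on $\PP^1$,
\[
\sum_j[\F_j:\F_k](1-g_j)-\epsilon=\chi(\O_{\ol C})=\delta+(f+1)\delta'.
\]
Since $\sum_j[\F_j:\F_k]\le\delta$, we obtain $\epsilon+\sum_jg_j\le(f+1)|\delta'|$.

As a sheaf on $\PP^1$, the quotient $\wt\O/\O_{\ol C}$ is killed by an ideal $\mathfrak a\subset\O_{\PP^1}$ of degree at most $\epsilon$. Let $\mathfrak b\subset\ol{\sI}$ be the ideal of $\varphi^{-1}(\ol D)$, and let $\m$ be the divisor of $\mathfrak a\mathfrak b\wt\O$. Then $\mathfrak a\mathfrak b\wt\O\subset\mathfrak b\subset\ol{\sI}$, and the support of $\m$ has the required form. The ideal $\mathfrak a\wt\O$ has degree at most $\delta\epsilon$. On each $C_j$, one of the forms defining $\sD$ is not identically zero, so $\mathfrak b\wt\O$ has degree at most $N\delta(f+1)$ there. The claim follows.
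\end{proof}

\smallskip\noindent\textbf{(Large degree)} Take the least $m\ge1$ with $2^{m/2}\ge3c_2f$. By Proposition \ref{prop:curve}, $[x]$ is a combination of unramified integral points of degree at most $\delta(m+1)$. This number is $O(\log f)$, with a constant depending only on $N$. It is less than $f$ when $f>f_0$, which proves (i).

\smallskip\noindent\textbf{(Bounded degree)} Suppose that $f\le f_0$ and that the components $Y_i$ of $\ol Y$ are geometrically irreducible. For each $i$, consider the dominant morphism
\[
(Y_i\cap\{l_0\ne0\})\times\{\ol H\ne0\}\to\Aff^{1+d},\qquad (y,t)\mapsto\Big(t,\ \frac{\pr(y)-\ol\phi_0(t)}{\ol H(t)}\Big).
\]
Its source is geometrically irreducible. By Bertini's theorem (\cite[Section 6]{Jou83}), so is the inverse image of a general line. The inverse image of the line $t\mapsto(t,\ol\lambda+\ol\mu t)$ is the part of $\varphi^{-1}(Y_i)$ lying over $\{\ol H\neq0\}\subset\Aff^1$.

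Every component of $\ol C$ dominates $\PP^1$. So, for general $(\ol\lambda,\ol\mu)$, condition \eqref{eq:lm} holds and $\ol C$ has exactly one geometric component for each $Y_i$. As $f\le f_0$, all the data now vary in a family of finite type over $\Z$ depending only on $N$. By Lemma \ref{lem:general}, we can make this choice over $\F_k$ if $q\ge c_3$. Then $\F_j=\F_k$ for all $j$.

We may assume $c_3\ge(3c_2f_0)^2$, so that $m=1$ satisfies \eqref{eq:m}. All $\Sigma$-points are then $k$-rational, and Proposition \ref{prop:curve} gives (ii).
\end{proof}

\subsection*{Proof of the generation theorem}
For $\sD=\emptyset$, the following is Theorem \ref{thm:A}.

\begin{thm}\label{thm:main}
There is a constant $c(N)$ with the following properties. Let $\Gamma\subset h_0(X)$ be the subgroup generated by the integral points.
\begin{enumerate}
\item If $\sY$ is split and $q\ge c(N)$, then $\Gamma$ is generated by $\sX(\O_k)$.
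\item In general, $\Gamma$ is generated by unramified integral points of degree at most $c(N)$.
\end{enumerate}
\end{thm}
\begin{proof}
Assume first that $q\ge c_1$. By Proposition \ref{prop:ram}, Proposition \ref{prop:unr} (i) and induction on the degree, $\Gamma$ is generated by unramified integral points of degree at most $f_0$. Together with Proposition \ref{prop:unr} (ii), this proves (i).

For (ii), choose $n\geq1$ with $2^n\ge c_1$. The preceding argument applies over the unramified extensions of $k$ of degrees $n$ and $n+1$. Pulling an integral point back to these fields and pushing it forward, we see that $n\Gamma$ and $(n+1)\Gamma$ lie in the subgroup generated by unramified integral points of degree at most $(n+1)f_0$. Hence so does $\Gamma$.
\end{proof}

\begin{cor}
Let $X$ be a projective smooth geometrically connected variety over a global field $F$. For all but finitely many places $v$, and for every finite extension $L/F_v$, the group $CH_0(X_L)$ is generated by $X(L)$.
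\end{cor}
\begin{proof}
Spread out a projective embedding of $X$. The same $N$ works for almost all $v$ and all $L/F_v$, and only finitely many places have a residue field of order less than $c(N)$.
\end{proof}

\begin{cor}
In Theorem \ref{thm:A} $(\mathrm i)$, assume that $k$ is $p$-adic, $\sX$ is regular and $X$ is geometrically connected. A class in $\Br(X)$ has constant value on $X(k)$ if and only if it belongs to $\Br(\sX)+\Br(k)$.
\end{cor}
\begin{proof}
By \cite{SS14} and purity for the Brauer group \cite{Ces19}, the classes which pair trivially with $CH_0(X)$ are exactly those in $\Br(\sX)$. By Theorem \ref{thm:A}, they are the classes which vanish on $X(k)$.
\end{proof}

\section{Abelian varieties}\label{sec:AV}
For an abelian variety $A$ over $k$ with good reduction, we write $\sA$ for its N\'eron model and $\wh A$ for its formal group. By Zarhin's trick \cite{Zar85}, $A$ is a direct factor of the principally polarized abelian variety $(A\times A^\vee)^4$. Somekawa $K$-groups are additive in each variable. After replacing $g$ by $8g$, we may therefore assume in the proofs below that all abelian varieties are principally polarized. The cube of the bundle obtained from the Poincar\'e bundle and the polarization then embeds $\sA$ in a projective space. The dimension of this space and the Hilbert polynomial depend only on $\dim A$, so the degrees of the equations are bounded in terms of $\dim A$.

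\subsection*{Generators}
\begin{thm}\label{thm:symbols}
Let $G_1,\dots,G_r$ be as in Theorem \ref{thm:B}, and put $g=\sum_i\dim G_i$. Then $K(k;G_1,\dots,G_r)$ is generated by symbols over unramified extensions of $k$. There is a constant $q_0(g)$ such that it is generated by symbols over $k$ if $q\ge q_0(g)$.
\end{thm}
\begin{proof}
Take the N\'eron model of each abelian factor. If $G_1=\Gm$, take the conic $\{xy=\pi z^2\}\subset\PP^2_{\O_k}$, with boundary $\{z=0\}$. It is split and polystable, and the complement of the boundary has generic fiber $\Gm$. Its $\O_L$-points are the elements $x\in\O_L$ which divide $\pi$, and these generate $L^\times$.

Let $\sY$ be the product of these models, in its Segre embedding, and let $\sD$ be the inverse image of the boundary. By multilinearity, the integral points of $\sY\smallsetminus\sD$ generate the target of \eqref{eq:symb}. Now apply Theorem \ref{thm:main}.
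\end{proof}

\emph{For the rest of this section}, $k$ is a finite extension of $\Q_p$. We fix non-zero abelian varieties $A_1,\dots,A_r$ with good reduction, where $r\ge2$, and put
\[
K=K(k;A_1,\dots,A_r),\qquad g=\sum_i\dim A_i.
\]

\begin{lem}\label{lem:formal}
For every $n\ge1$, the group $K/n$ is generated by symbols $\{a_1,\dots,a_r\}_{L/k}$ with $L/k$ unramified and $a_i\in\wh A_i(\m_L)$ for all $i$. We may take $\F_L$ as large as we wish.
\end{lem}
\begin{proof}
For an unramified extension $L'/L$, the norm maps on $A_i(L')$ and on $\wh A_i(\m_{L'})$ are surjective, by Lang's theorem and the surjectivity of the trace (\Cf \cite[Section 4]{Maz72}).

By Theorem \ref{thm:symbols}, we start with a symbol over an unramified extension $L$. The group $\ol A_1(\ol{\F}_k)$ is divisible. So there is an unramified $L'/L$ with $a_1\in nA_1(L')+\wh A_1(\m_{L'})$. Writing $a_2$ as a norm from $L'$ and using the projection formula, we may assume that $a_1$ lies in the formal group. Next treat $a_2,\dots,a_r$ in turn in the same way, each time writing $a_1$ as the norm of a point of the formal group. The last step also allows us to enlarge $L$.
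\end{proof}

\begin{lem}\label{lem:R}
Let $L/k$ be unramified.
\begin{enumerate}
\item We have $p^{R+2}\wh A_i(\m_L)\subset\wh A_i(p^2\O_L)$.
\item The different of $L/\Q_p$ contains $p^{R+1}$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Modulo $p$, multiplication by $p$ factors through the Frobenius. It thus maps $\wh A_i(\m_L^n)$ into $\wh A_i(\m_L^{n'})$, where $n'=\min(pn,n+e_k)$. Starting from $n=1$, we reach $n>e_k/(p-1)$ after at most $R$ steps. Each further step adds $e_k$.

\smallskip\noindent(ii) The different has $p$-adic valuation at most $1+v_p(e_k)$ (\cite[Chapter III, Section 6]{Ser79}), and $e_k<p^{R+1}$.
\end{proof}

\subsection*{Abelian integrals in families}
Let $L/k$ be unramified with $\F_L$ sufficiently large. Consider $\prod_i\sA_i$ over $\O_L$ in its Segre embedding. By Bertini's theorem \cite{AK79}, there are $g-1$ quadrics through the origin which cut out a smooth curve
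\[
\sC\subset\sA_1\times\dots\times\sA_r
\]
over $\O_L$, with geometrically connected fibers. Let $\sJ$ be its Jacobian, and let $z$ be a formal parameter of $\sC$ at the origin. Choose $\O_L$-bases of the invariant differentials of $\sA_i$ and of $\sJ$. Restricting them to $\sC$ and integrating from the origin, we obtain power series without constant term
\[
\ell_{ij}(z)\quad(1\le i\le r,\ 1\le j\le\dim A_i),\qquad \ell_j(z)\quad(1\le j\le\dim J).
\]
In each of them, the coefficient of $z^n$ lies in $n^{-1}\O_L$, and so has absolute value at most $n$. Define two finite families of power series:
\begin{align*}
\sF_1&=\Big\{\prod_{i\in I}\ell_{ij_i}\ \Big|\ I\subset\{1,\dots,r\},\ 1\le j_i\le\dim A_i\Big\},\\
\sF_2&=\Big\{\prod_{i=1}^r\ell_{ij_i}\ \Big|\ 1\le j_i\le\dim A_i\Big\}\cup\{\ell_j\}_j.
\end{align*}
The family $\sF_1$ contains the constant $1$, for $I=\emptyset$.

\begin{lem}\label{lem:dual}
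There are integers $D_0$ and $\kappa$, depending only on $g$, such that the above choices can be made with the following property. For $a=1,2$ and each $f\in\sF_a$, there is a linear form in the coefficients of $1,z,\dots,z^{D_0}$, with coefficients in $p^{-\kappa}\O_L$, which is $1$ on $f$ and $0$ on the other members of $\sF_a$.
\end{lem}
\begin{proof}
The embedded abelian schemes $\sA_i$, together with the quadrics defining $\sC$, are parametrized by a scheme of finite type over $\Z$ which depends only on $g$ (\cite[Chapters 6 and 7]{MFK94}). Cover it by finitely many affine open subsets $\Spec\Lambda$ over which the Lie algebras of $\sA_i$ and $\sJ$, and the conormal bundle of the origin in $\sC$, are free. On each of them, fix bases and a formal parameter $z$. Our data come from a homomorphism $\Lambda\to\O_L$ for one of these rings, and we use the induced bases and parameter. The families $\sF_a$ are then specializations of families in $\Lambda_\Q[\![z]\!]$.

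Consider any point of $\Spec\Lambda_\Q$. No non-zero regular differential on the corresponding curve is exact. By Ostrowski's theorem, primitives which satisfy an algebraic relation over the function field satisfy a linear one with constant coefficients (\cite{Ost46}, \cite{Kol68}). So the series $\ell_j$ are algebraically independent. By the Lefschetz hyperplane theorem, restriction of invariant differentials from $\prod_iA_i$ to the curve is injective. Hence the $\ell_{ij}$ are linearly independent linear forms in the $\ell_j$. Since $r\ge2$, each of $\sF_1$ and $\sF_2$ is linearly independent at the point.

It follows that the maximal minors of the matrix of Taylor coefficients of $\sF_a$ generate the unit ideal of $\Lambda_\Q$. Finitely many minors suffice. Thus the matrix, truncated at some order $D_0$, has a left inverse over $\Lambda_\Q$. Let $\kappa\ge1$ be a common denominator of its entries. It depends only on $g$, and $\kappa^{-1}\in p^{-\kappa}\O_L$.
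\end{proof}

\subsection*{Upper bound for the exponent}
\begin{thm}\label{thm:exp}
There is an integer $b(g)$ such that $K$ is the direct sum of a divisible group and a finite group annihilated by $p^{b(g)(R+1)}$.
\end{thm}
\begin{proof}
By Lemma \ref{lem:formal}, we have $K/n=0$ for $n$ prime to $p$. Let $k'/k$ be an unramified extension of degree prime to $p$ with $\#\F_{k'}\ge q_0(g)$. By Theorem \ref{thm:symbols} and the norm from $k'$, the group $K/p$ is a quotient of $\bigotimes_iA_i(k')/p$, and hence is finite. An abelian group whose quotients modulo $n$ have bounded order is the direct sum of a finite group and a divisible group (\cite[Lemma 3.4.4]{RS00}). It is therefore enough to show that every character
\[
\chi\colon K\to\Q_p/\Z_p
\]
of finite order is killed by $p^{b(g)(R+1)}$.

\smallskip\noindent\textbf{(Passing to logarithms)} Fix an unramified $L/k$ with large residue field, and a curve $\sC$ as in Lemma \ref{lem:dual}. The logarithm identifies $\wh A_i(p^2\O_L)$ with $p^2\Lie(\sA_i)(\O_L)$, and similarly for $\sJ$. On these lattices we have the $\Z_p$-multilinear form
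\[
\beta(u_1,\dots,u_r)=\chi(\{\exp u_1,\dots,\exp u_r\}_{L/k}).
\]
By Lemmas \ref{lem:formal} and \ref{lem:R} (i), it suffices to kill $\beta$ by $p^{b'(R+1)}$, with $b'$ depending only on $g$.

By \eqref{eq:symb}, the character $\chi$ induces a character of $A_0(C)=J(L)$. We regard its restriction to $\wh J(p^2\O_L)$ as a linear form $\lambda$ on $p^2\Lie(\sJ)$. Lift $\beta$ and $\lambda$, on $\Z_p$-bases, to $\Q_p$-valued forms $\wt\beta$ and $\wt\lambda$. Let $x(z)\in C(L)$ be the point with parameter $z\in p^2\O_L$. Computing $\chi$ on $[x(z)]-[0]$ in two ways, we find
\begin{equation}\label{eq:F}
F(z):=\wt\beta\big((\ell_{1j}(z))_j,\dots,(\ell_{rj}(z))_j\big)-\wt\lambda\big((\ell_j(z))_j\big)\in\Z_p\qquad(z\in p^2\O_L).
\end{equation}

Let $\sigma$ run through the embeddings $L\to\ol{\Q}_p$ over $\Q_p$. They form a basis of the $\Q_p$-linear maps $L\to\ol{\Q}_p$. Expanding $\wt\beta$ and $\wt\lambda$ in this basis, we obtain $F(z)=\Phi((\sigma z)_\sigma)$, where
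\[
\Phi\big((Z_\sigma)_\sigma\big)=\sum_{\substack{\sigma_1,\dots,\sigma_r\\ j_1,\dots,j_r}}\beta_{\underline\sigma,\underline j}\prod_{i=1}^r\ell_{ij_i}^{\sigma_i}(Z_{\sigma_i})-\sum_{\sigma,j}\lambda_{\sigma,j}\,\ell_j^\sigma(Z_\sigma).
\]
Let $M$ be the largest absolute value of the coefficients $\beta_{\underline\sigma,\underline j}$ and $\lambda_{\sigma,j}$. The values of $\wt\beta$ have absolute value at most $M$, so we have to show that $M\le p^{b'(R+1)}$. We may assume $M>0$.

Write $\|\cdot\|$ for the largest absolute value of a coefficient of a polynomial, and $\Phi_n$ for the homogeneous part of $\Phi$ of degree $n$. We have
\begin{equation}\label{eq:upper}
\|\Phi_n\|\le n^rM.
\end{equation}

\begin{oneclaim}
With $D=rD_0$, we have $M\le p^{r\kappa}\max_{n\le D}\|\Phi_n\|$.
\end{oneclaim}
\begin{proof}
First set all the variables except one $Z_\sigma$ equal to zero. The result is a linear combination of the members of $\sF_2^\sigma$. The forms of Lemma \ref{lem:dual}, conjugated by $\sigma$, extract the $\lambda_{\sigma,j}$ and those $\beta_{\underline\sigma,\underline j}$ for which every $\sigma_i$ equals $\sigma$.

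Next take an index $(\underline\sigma,\underline j)$ in which at least two embeddings occur, and set the variables which do not occur equal to zero. Each product in the first sum defining $\Phi$ has the form $\prod_\sigma f_\sigma^\sigma(Z_\sigma)$ with $f_\sigma\in\sF_1$, and the family $(f_\sigma)$ determines its index. In each remaining variable $Z_\sigma$, apply the form dual to the member $f_\sigma$ belonging to our index. These forms kill constants. So they kill the second sum, each of whose terms involves only one variable, and they extract $\beta_{\underline\sigma,\underline j}$.

In both cases at most $r$ forms are used, and the claim follows.
\end{proof}

\smallskip\noindent\textbf{(Using integrality)} Choose a $\Z_p$-basis $(w_\nu)$ of $\O_L$, and put $z=p^2\sum_\nu w_\nu y_\nu$. Then $F$ is a power series in the $y_\nu$, whose homogeneous part $F_n$ is obtained from $\Phi_n$ by the substitution $Z_\sigma=p^2\sum_\nu\sigma(w_\nu)y_\nu$. The inverse substitution is $y_\nu=p^{-2}\sum_\sigma\sigma(w_\nu^*)Z_\sigma$, where $(w_\nu^*)$ is the dual basis for the trace form. By Lemma \ref{lem:R} (ii) and \eqref{eq:upper},
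\begin{equation}\label{eq:compare}
\|\Phi_n\|\le p^{(R+3)n}\|F_n\|,\qquad \|F_n\|\le p^{-2n}n^rM.
\end{equation}

For a polynomial $P$ of total degree at most $D'$, in any number of variables, we have
\begin{equation}\label{eq:Mahler}
\|P\|\le p^{D'}\sup_{y_\nu\in\Z_p}|P(y)|.
\end{equation}
Indeed, $P=\sum_\alpha c_\alpha\prod_\nu\binom{y_\nu}{\alpha_\nu}$, where the $c_\alpha$ are iterated differences of values of $P$. The denominator $\prod_\nu\alpha_\nu!$ divides $D'!$, whose $p$-adic valuation is at most $D'$. It is here that the degree $[L:\Q_p]$ drops out of the estimate.

Choose $n_0\ge D$, depending only on $g$, such that $n^r\le2^{n/2}$ for $n\ge n_0$. Put
\[
D'=n_0+2r\kappa+2(R+3)D.
\]
By \eqref{eq:F} and \eqref{eq:compare}, the values of $\sum_{n\le D'}F_n$ at points with coordinates in $\Z_p$ have absolute value at most $\max(1,p^{-3D'/2}M)$. The claim, \eqref{eq:compare} and \eqref{eq:Mahler} now give
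\[
M\le p^{\,r\kappa+(R+3)D+D'}\max\big(1,\ p^{-3D'/2}M\big).
\]
Since $D'/2>r\kappa+(R+3)D$, the maximum cannot be attained by its second entry. Therefore
\[
M\le p^{\,r\kappa+(R+3)D+D'}\le p^{\,b'(R+1)}
\]
for an integer $b'$ depending only on $g$, as required.
\end{proof}

\begin{cor}
Let $X$ be a product of projective smooth curves with rational points over a $p$-adic field, whose Jacobian varieties have good reduction. Let $g$ be the sum of their genera. Then the Albanese kernel of $X$ is the direct sum of a divisible group and a finite group annihilated by $p^{b(g)(R+1)}$.
\end{cor}
\begin{proof}
We may take $b$ to be increasing. Combine \eqref{seq:RS} with Theorem \ref{thm:exp}.
\end{proof}

\begin{cor}\label{cor:pot}
Suppose that $A_1,\dots,A_r$ have only potentially good reduction. Then $K(k;A_1,\dots,A_r)$ is the direct sum of a divisible group and a group whose exponent is finite and bounded in terms of $g$, $p$ and $e_k$.
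\end{cor}
\begin{proof}
The $A_i$ acquire good reduction over the field $k'$ generated by their $15$-torsion points (\cite{ST68}), whose degree is bounded in terms of $g$. By Theorem \ref{thm:exp} over $k'$ and the norm from $k'$, there is an integer $n\ge1$, bounded as stated, such that $nK$ lies in a divisible subgroup of $K$. A divisible subgroup is a direct summand.
\end{proof}

\begin{ex}\label{ex:sharp}
Let $E$ be the canonical lift of an ordinary elliptic curve over a finite field containing the coordinates of its $p^n$-torsion points. It is defined over an unramified extension $k_0$ of $\Q_p$. Put $k=k_0(\mu_{p^n})$, so that $R=n$ and $E[p^n]\simeq\mu_{p^n}\oplus\Z/p^n$. The Kummer image of $\wh E(\m_k)$ in $H^1(k,\mu_{p^n})$ is $\O_k^\times/p^n$. On the formal group, the $\mu_{p^n}^{\otimes2}$-component of the Galois symbol of \cite{Som90} on $K(k;E,E)$ is thus the Hilbert symbol of two units. This takes a value of order $p^n$, because $k(\mu_{p^{2n}})/k$ is totally ramified and is cyclic of degree $p^n$. Hence the finite part of $K(k;E,E)$ has exponent at least $p^R$.
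\end{ex}

\end{document}
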